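\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\IC}{\mathbb{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\Lop}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\im}{\mathrm{i}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Optimal exponents in non-local self-improvement}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The optimal regularity is investigated for linear non-local elliptic equations of order $2\alpha$ whose kernel is measurable with bounds $\lambda$ and $\lambda^{-1}$. For systems, the exact threshold in the scale $W^{s,2}$ is computed. For real equations and every $p\in[2,\infty]$, the threshold in the scale $W^{s,p}$ is shown to exceed $2\alpha/p$ by an amount comparable to $\lambda/\sqrt p+\lambda^2$. This sharpens results of Kuusi--Mingione--Sire, Auscher--Bortz--Egert--Saari and Mosconi.
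\end{abstract}
\maketitle

\section{Introduction}

Let $n\ge2$ and $\alpha\in(0,1)$. This paper is about solutions $u\in W^{\alpha,2}(\R^n;\IC^N)$ to
\begin{equation}\label{eq:main}
\iint A(x,y)\frac{(u(x)-u(y))\cdot\overline{(\phi(x)-\phi(y))}}{|x-y|^{n+2\alpha}}\dd x\dd y=\int f\cdot\overline{\phi}\dd x\qquad(\phi\in C_0^\infty),
\end{equation}
where the $N\times N$ matrix $A$ is only known to be measurable and to satisfy, for some $\lambda\in(0,1)$,
\begin{equation}\label{eq:ell}
\Re\big(A(x,y)\zeta\cdot\overline\zeta\big)\ge\lambda|\zeta|^2,\qquad |A(x,y)\zeta|\le\lambda^{-1}|\zeta|\qquad(\zeta\in\IC^N).
\end{equation}
After work of Bass--Ren \cite{BR}, it was discovered by Kuusi--Mingione--Sire \cite{KMS} that solutions belong to $W^{\alpha+\eps,2+\eps}$ for some $\eps>0$. Auscher--Bortz--Egert--Saari \cite{ABES} derived this from \v{S}ne\u{\i}berg's perturbation lemma, for complex kernels and with scaling-critical data. See \cite{Sch,LS,MS} for non-linear equations and bounded domains. None of these works determines $\eps$. The question of sharp upper bounds is raised by Balci--Diening--Kassmann--Lee \cite{BDKL}, who construct a non-local Meyers example. Their solution lies in $W^{s,2}_{\rm loc}$ for all $s<1$, so it does not limit the gain of differentiability at $p=2$.

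For a class of kernels satisfying \eqref{eq:ell}, let $s^*(p)$ be the supremum of those $s\in(0,1)$ for which all solutions with $f\in L^1\cap L^\infty$ belong to $W^{s,p}$. For \emph{systems} of arbitrary size we find $s^*(2)$ exactly. It is the unique solution $s_\kappa\in(\alpha,\min\{1,2\alpha\})$ of
\begin{equation}\label{eq:exact}
\frac{I(\alpha)^2}{I(s)I(2\alpha-s)}=1-\kappa^2,\qquad I(s):=\frac{2\pi^{n/2}\,\Gamma(1-s)}{4^s\,s\,\Gamma(n/2+s)},
\end{equation}
where $\kappa=\lambda^2$ for general kernels and $\kappa=2\lambda/(1+\lambda^2)$ for Hermitian ones. For a single \emph{complex} equation we show $s^*(2)-\alpha\simeq\lambda^2$. For a single \emph{real} equation we cover the whole range of $p$:
\begin{equation}\label{eq:real}
s^*(p)-\frac{2\alpha}{p}\simeq\frac{\lambda}{\sqrt p}+\lambda^2\qquad(2\le p\le\infty).
\end{equation}
The constants in both equivalences depend only on $n$ and $\alpha$. In particular, the best H\"older exponent is comparable to $\lambda^2$, the inverse of the ellipticity ratio. Mosconi \cite{Mos} had obtained the lower bound $c_\delta\lambda^{2+\delta}$ for all $\delta>0$. For second order equations in dimension $n\ge3$, Guerra \cite{Gue} recently showed that the exponent can be exponentially small in $1/\lambda$.

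Let us describe the arguments. In Section~\ref{sec:form} we rewrite \eqref{eq:main} as a Beltrami-type equation for $u(x)-u(y)$, following the method of Bojarski \cite{Boj}, see also \cite{IS,Kos}. The operator that replaces the Beurling transform is a reflection in a line at each frequency, so its weighted $L^2$-norms can be computed. This gives the main theorem of \cite{ABES} with an explicit range in Section~\ref{sec:global}.

The lower bound in \eqref{eq:real} is proved in Section~\ref{sec:real} and is not perturbative. We test the equation with
\[
(u-k)_+^{p-2}\exp\Big(\delta\int_0^1\frac{|\{u\le k\}\cap B(x,r)|}{|B(x,r)|}\frac{\dd r}{r}\Big).
\]
Exponential weights of this kind are in the spirit of Agmon \cite{Agm}. Ours produces an error of relative size $\delta^2/(\lambda^2p)$ compared to the interaction across the level $k$, which is the ``good term'' of \cite{CCV,Coz}. Integration in $k$ then gives the Sobolev estimate, without any iteration.

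Section~\ref{sec:opt} contains the matching examples. There we also prove that $s^*(2)>s_\kappa$ for real equations, so \eqref{eq:exact} does not extend to them. We do not determine the exact value of $s^*(p)$ for $N=1$, nor for systems when $p>2$.

\section{Notation}

Function spaces are over $\R^n$ unless indicated otherwise, and $B_r:=B(0,r)$. We write $Du(x,y):=u(x)-u(y)$ and $\mathrm{d}\nu:=|x-y|^{-n-2\alpha}\dd x\dd y$. For $s\in(0,1)$ and $p\in(1,\infty)$ let
\[
X^{s,p}:=L^p\big(|x-y|^{-n-sp}\dd x\dd y\big),\qquad [u]_{s,p}:=\|Du\|_{X^{s,p}},\qquad\|u\|_{s,p}:=\|u\|_p+[u]_{s,p}.
\]
The last norm defines $W^{s,p}$, and for $p=\infty$ we use the H\"older seminorm. If $u\in L^2$, $p\ge2$ and $[u]_{s,p}<\infty$, then $u\in W^{s,p}$, as one sees by subtracting a mollification of $u$. The completion of $C_0^\infty$ for $[\,\cdot\,]_{\alpha,2}$ is $\dot W^{\alpha,2}\subset L^{2n/(n-2\alpha)}$. We always put
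\[
s':=2\alpha-s,\qquad 1/p+1/p'=1.
\]
The left-hand side of \eqref{eq:main} is denoted by $\cE_{\alpha,A}(u,\phi)=\langle\Lop_{\alpha,A}u,\phi\rangle$. It does not change if $A$ is replaced by $\frac12(A(x,y)+A(y,x))$.

The constant in \eqref{eq:exact} is $I(s)=\int|\e^{\im z_1}-1|^2|z|^{-n-2s}\dd z$, so that $\Lop_{s,1}=I(s)(-\Delta)^s$. By the Cauchy--Schwarz inequality $(\log I)''>0$, and $I$ blows up at $0$ and $1$. Hence
\[
\omega(s):=\Big(1-\frac{I(\alpha)^2}{I(s)I(s')}\Big)^{1/2}
\]
increases strictly from $0$ to $1$ on $[\alpha,\min\{1,2\alpha\})$, and $\omega(s)\simeq s-\alpha$. With $\kappa$ as in the introduction we have $\omega(s_\kappa)=\kappa$, and so $s_\kappa-\alpha\simeq\kappa$.

The constants $c,c_j,C_j$ depend only on $n$ and $\alpha$. Unless we say otherwise, those hidden in $\lesssim$ may also depend on $\lambda$ and on the exponents, but not on $A$ in any other way.

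\section{The Dirichlet form as a Beltrami operator}\label{sec:form}

Let $P$ be the orthogonal projection of $X^{\alpha,2}=L^2(\nu)$ onto $D\dot W^{\alpha,2}$ and let $S:=2P-1$. We shall use a standard property of the fractional Laplacian. If $s,s'\in(0,1)$, $p\in(1,\infty)$ and $w\in\dot W^{\alpha,2}$, then
\begin{equation}\label{eq:lift}
|\cE_{\alpha,1}(w,\phi)|\le M[\phi]_{s',p'}\quad(\phi\in C_0^\infty)\qquad\Longrightarrow\qquad[w]_{s,p}\lesssim M.
\end{equation}
This expresses that $(-\Delta)^\alpha$ maps the homogeneous Besov space $\dot B^s_{p,p}$ isomorphically onto the dual of $\dot B^{s'}_{p',p'}$, see \cite[Ch.~5]{Tri}. If $PF=Dw$, then $\cE_{\alpha,1}(w,\phi)=\int F\cdot\overline{D\phi}\dd\nu$. So \eqref{eq:lift} and H\"older's inequality show that $S$ is bounded for the norm of $X^{s,p}$. We denote the bound by $\|S\|_{s,p}$. It does not depend on $N$, by the Marcinkiewicz--Zygmund theorem.

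\begin{lem}\label{lem:S}
For $\alpha\le s<\min\{1,2\alpha\}$ we have
\[
\|S\|_{s,2}=\Big(\frac{1+\omega(s)}{1-\omega(s)}\Big)^{1/2}.
\]
Moreover, $\|S\|_{s,p}\le\e^{Cd}$ with $C=C(n,\alpha)$, provided $d:=\max\{|s-\alpha|,|\frac1p-\frac12|\}\le c$.
\end{lem}

\begin{proof}
Write $y=x+z$ and take the Fourier transform in $x$. Then $Du$ becomes $\hat u(\xi)e_\xi(z)$ with $e_\xi(z):=1-\e^{\im\xi\cdot z}$, and $P$ acts at frequency $\xi$ by
\[
F\mapsto\frac{e_\xi}{I(\alpha)|\xi|^{2\alpha}}\int F(z)\overline{e_\xi(z)}\frac{\dd z}{|z|^{n+2\alpha}}.
\]
On $L^2(|z|^{-n-2s}\dd z)$ this is an idempotent of rank one and norm $m=\sqrt{I(s)I(s')}/I(\alpha)=(1-\omega(s)^2)^{-1/2}$. It is therefore unitarily equivalent to $\left(\begin{smallmatrix}1&t\\0&0\end{smallmatrix}\right)\oplus0$ with $t^2=m^2-1$. The matrix $\left(\begin{smallmatrix}1&2t\\0&-1\end{smallmatrix}\right)$ has norm $m+t$, which gives the formula.

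The spaces $X^{s,p}$ form a complex interpolation scale in $(s,1/p)$ by the Stein--Weiss theorem \cite[Ch.~5]{BL}. Thus $S$ is uniformly bounded on a small square centered at $(\alpha,1/2)$. At the center its norm is $1$, and we interpolate between the center and the boundary.
\end{proof}

\begin{prop}\label{prop:apriori}
Let $s\in[\alpha,1)$ and $p\in[2,\infty)$ satisfy one of the conditions
\begin{equation}\label{eq:range}
{\rm(a)}\quad p=2\ \text{ and }\ s<s_\kappa,\qquad\qquad{\rm(b)}\quad s-\alpha<c\kappa\ \text{ and }\ p-2<c\kappa,
\end{equation}
where $c=c(n,\alpha)>0$ is small. If $u\in\dot W^{\alpha,2}$ and $|\cE_{\alpha,A}(u,\phi)|\le M[\phi]_{s',p'}$ for all $\phi\in C_0^\infty$, then $[u]_{s,p}\lesssim M$.
\end{prop}

\begin{proof}
We may assume
\[
2\Re(A\zeta\cdot\overline\zeta)\ge\kappa\big(|\zeta|^2+|A\zeta|^2\big).
\]
Indeed, for general kernels this holds after replacing $A$ by $\lambda A$, and for Hermitian kernels it is the inequality $(A-\lambda)(\lambda^{-1}-A)\ge0$. Consequently, $\mu:=(1-A)(1+A)^{-1}$ satisfies
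\[
\|\mu\|_\infty\le\Big(\frac{1-\kappa}{1+\kappa}\Big)^{1/2}\le\e^{-\kappa},
\]
and Lemma~\ref{lem:S} yields $\|\mu\|_\infty\|S\|_{s,p}<1$ in both cases.

Define $w$ by $Dw=P(ADu)$. Then $\cE_{\alpha,1}(w,\cdot)=\cE_{\alpha,A}(u,\cdot)$, so $[w]_{s,p}\lesssim M$ by \eqref{eq:lift}. For $F:=(1+A)Du$ we compute
\[
S\mu F=S(1-A)Du=Du-2Dw+ADu=F-2Dw.
\]
Hence $F=2\sum_{j\ge0}(S\mu)^jDw$ in $X^{\alpha,2}$. The series also converges in $X^{s,p}$, and $|Du|\le|F|$.
\end{proof}

\section{Global results for systems}\label{sec:global}

Fix $\beta\in(0,1)$ and a bounded measurable kernel $B$. As in \cite{KMS,ABES}, we call $u\in W^{\alpha,2}$ a \emph{weak solution} to
\begin{equation}\label{eq:nonloc}
\Lop_{\alpha,A}u=\Lop_{\beta,B}g+f
\end{equation}
if both sides agree when tested against $C_0^\infty$.

\begin{thm}\label{thm:global}
Let $s\in(\alpha,1)$ and $p\in[2,\infty)$ satisfy {\rm(a)} or {\rm(b)} in \eqref{eq:range}. Suppose that
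\[
f\in L^r,\qquad\frac1r=\frac1p+\frac{2\alpha-s}{n},
\]
and that either $2\beta<s'$ and $g\in L^q$ with $\frac1q=\frac1p+\frac{s'-2\beta}{n}$, or $0<2\beta-s'<1$ and $g\in W^{2\beta-s',p}$. Then every weak solution to \eqref{eq:nonloc} belongs to $W^{s,p}$, and
\[
[u]_{s,p}\lesssim\|f\|_r+\|B\|_\infty\|g\|,
\]
where $g$ is measured in the space just named.
\end{thm}

\begin{proof}
We have $s'p'<n$. Under the stated assumptions, \cite[Lem.~4.2, Lem.~4.3, Cor.~4.5]{ABES} give
\[
\Big|\int f\cdot\overline\phi\,\Big|\lesssim\|f\|_r[\phi]_{s',p'},\qquad|\cE_{\beta,B}(g,\phi)|\lesssim\|B\|_\infty\|g\|\,[\phi]_{s',p'}.
\]
These estimates involve only absolute values and so hold for every $N$. Now apply Proposition~\ref{prop:apriori}.
\end{proof}

For $N=1$ this is \cite[Thm.~4.6]{ABES} with an explicit range. Tracking the constants in \v{S}ne\u{\i}berg's lemma there leads to a range of size $\lambda^2$. We shall see that this order is optimal for complex kernels. For real kernels, (b) enlarges it to $\lambda$, which is optimal as well.

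\section{Real kernels}\label{sec:real}

In this section $N=1$ and $\lambda\le A\le\lambda^{-1}$. We may take $A$ symmetric and all functions real.

\begin{thm}\label{thm:real}
There exists $c=c(n,\alpha)>0$ such that the following holds. Let $p\in[2,\infty]$ and $s>0$ satisfy
\[
\frac{2\alpha}p\le s<\frac{2\alpha}p+c\Big(\frac\lambda{\sqrt p}+\lambda^2\Big),
\]
and let $f\in L^r$ with $\frac1r=\frac1p+\frac{2\alpha-s}n$. Then every weak solution to $\Lop_{\alpha,A}u=f$ belongs to $W^{s,p}$, and $[u]_{s,p}\lesssim\|f\|_r$.
\end{thm}

\subsection{A weight adapted to a level set}

For a measurable set $E\subset\R^n$ and $\eps\in[0,1)$ put
\[
h_{E,\eps}(x):=\int_\eps^1\frac{|E\cap B(x,r)|}{|B(x,r)|}\frac{\dd r}r,\qquad V_E(x):=\int_E\frac{\dd z}{|x-z|^{n+2\alpha}},\qquad h_E:=h_{E,0}.
\]
If $\eps>0$, then $h_{E,\eps}$ is bounded and Lipschitz. We fix $\tau:=2\alpha/(1+\alpha)$, so that $\alpha<\tau<\min\{1,2\alpha\}$.

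\begin{lem}\label{lem:weight}
Let $V_E(x)<\infty$ and $\rho:=(1+V_E(x))^{-1/(2\alpha)}$. There is $C_0\ge1$ such that for all $y\in\R^n$,
\[
h_{E,\eps}(x)\le C_0+\log\frac1\rho,\qquad h_{E,\eps}(x)-h_{E,\eps}(y)\le C_0\log\Big(1+\frac{|x-y|^\tau}{\rho^\tau}\Big).
\]
\end{lem}

\begin{proof}
Constants in this proof depend only on $n,\alpha$. The density of $E$ in $B(x,r)$ is at most $\min\{1,C(r/\rho)^{2\alpha}\}$, which gives the first bound. Let $d:=|x-y|$. If $z\in B(x,r)\setminus B(y,r)$, then $|x-z|<r\le|x-z|+d$. Thus,
\[
h_{E,\eps}(x)-h_{E,\eps}(y)\lesssim\int_E\int_{|x-z|}^{|x-z|+d}\frac{\dd r}{r^{n+1}}\dd z\lesssim\int_E\min\Big\{1,\frac d{|x-z|}\Big\}\frac{\dd z}{|x-z|^n}.
\]
We split the last integral at $|x-z|=\rho$. If $d\le\rho$, we bound the minimum by $(d/|x-z|)^\tau$ and get at most $d^\tau(\rho^{2\alpha-\tau}V_E(x)+C\rho^{-\tau})\lesssim(d/\rho)^\tau$. If $d>\rho$, we get at most $\rho^{2\alpha}V_E(x)+C(1+\log(d/\rho))$. The second bound follows.
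\end{proof}

\begin{lem}\label{lem:point}
Let $q\ge2$, $a,b>0$ and $0<\eta_2\le\eta_1\le\e^t\eta_2$. Then
\[
(a-b)(a^{q-1}\eta_1-b^{q-1}\eta_2)\ge-a^q\eta_1\Theta(t),\qquad\Theta(t):=\frac{t^2}{q-1}\,\e^{t/(q-1)}.
\]
\end{lem}

\begin{proof}
The left-hand side can be negative only if $a<b<a\e^{t/(q-1)}$. In that case $b-a\le a\frac t{q-1}\e^{t/(q-1)}$ and $a^{q-1}\eta_1-b^{q-1}\eta_2\le a^{q-1}(\eta_1-\eta_2)\le a^{q-1}\eta_1t$.
\end{proof}

The next estimate is the core of the argument.

\begin{lem}\label{lem:key}
There exists $c_0\in(0,1)$ with the following property. Let $q\ge2$ and $0<\delta\le c_0\lambda\sqrt q$. Let $u\in W^{\alpha,2}$ satisfy $|u|\le1$ and $|\cE_{\alpha,A}(u,\phi)|\le\|\phi\|_1$ for $\phi\in C_0^\infty(B_2)$. Then, uniformly in $k\in[-1,1]$,
\[
\int_{B_1}(u-k)_+^q\,\e^{\delta h_E}\,V_E\dd x\lesssim1,\qquad E:=\{u\le k\}.
\]
\end{lem}

\begin{proof}
Fix $\eps>0$ and put
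\[
v:=(u-k)_+,\quad W:=1+V_E,\quad\zeta(x):=(\tfrac32-|x|)_+,\quad\eta:=\e^{\delta h_{E,\eps}}\zeta^{2q},\quad\phi:=v^{q-1}\eta.
\]
Then $\phi\in W^{\alpha,2}$ has compact support in $B_2$ and is an admissible test function. Since $v\le2$ and $\int v^2V_E\le[u]_{\alpha,2}^2$, the quantity $J:=\int v^q\eta W$ is finite. Taking $c_0$ small, we may assume $2C_0\delta\le\alpha(q-1)$.

We bound the symmetric function $G:=Du\,D\phi$ from below. It vanishes on $E\times E$. For $x\notin E$ and $y\in E$ we have $G\ge v(x)^q\eta(x)$. It remains to consider $x,y\notin E$, where by symmetry we may assume $\eta(x)\ge\eta(y)$, and also $\eta(x)>0$. Let $d:=|x-y|$.

If $d\ge\zeta(x)/2$, we use $G\ge-2\phi(x)$, which holds because $G<0$ forces $v(x)<v(y)$. If $d<\zeta(x)/2$, then Lemma~\ref{lem:weight} gives $\eta(x)\le\e^{t_1+t_2}\eta(y)$ with
\[
t_1:=\delta C_0\log\big(1+d^\tau W(x)^{\tau/(2\alpha)}\big),\qquad t_2:=4qd/\zeta(x)\le2q.
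\]
We apply Lemma~\ref{lem:point} and use $\Theta(t_1+t_2)\le\Theta(2t_1)+\Theta(2t_2)$. In both cases we arrive at
\[
G(x,y)\ge-v(x)^q\eta(x)\Theta(2t_1)-C(q)\,\phi(x)\min\{1,d^2/\zeta(x)^2\}.
\]
By scaling, and since $\alpha<\tau<1$,
\[
\int\frac{\Theta(2t_1)}{|x-y|^{n+2\alpha}}\dd y\le\frac{4C_0^2\delta^2}{q-1}W(x)\int\frac{\log^2(1+|z|^\tau)\,(1+|z|^\tau)^\alpha}{|z|^{n+2\alpha}}\dd z\le C_1\frac{\delta^2}qW(x).
\]
Using $A\ge\lambda$ for the positive contributions and $A\le\lambda^{-1}$ for the negative ones, we obtain
\[
\int\phi\ \ge\ \cE_{\alpha,A}(u,\phi)\ \ge\ 2\lambda\int v^q\eta V_E-\frac{2C_1\delta^2}{\lambda q}J-C(n,\alpha,\lambda,q)\int\phi\,\zeta^{-2\alpha}.
\]
If $C_1c_0^2\le1/2$, the coefficient of $J$ is at most $\lambda$. Since $\int v^q\eta V_E\ge J-2\int\phi$, H\"older's inequality now yields
\[
J\lesssim\int v^{q-1}\eta\,\zeta^{-2\alpha}\le J^{1-1/q}\Big(\int\eta\,\zeta^{-2\alpha q}W^{1-q}\Big)^{1/q}.
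\]
By Lemma~\ref{lem:weight}, $\e^{\delta h_{E,\eps}}\lesssim W^{\delta/(2\alpha)}\le W^{q-1}$. So the last integral, and hence $J$, is bounded independently of $\eps$ and $k$. Let $\eps\to0$.
\end{proof}

\subsection{A local estimate}

From now on,
\[
s_0=s_0(p):=\frac{2\alpha}p+c_1\frac\lambda{\sqrt p},
\]
where $c_1\le c_0/4$ is so small that $s_0<\min\{1,2\alpha\}$ for all $p\ge2$ and $\alpha+c_1\lambda<s_\kappa$. The latter is possible because $\kappa=2\lambda/(1+\lambda^2)\ge\lambda$.

\begin{prop}\label{prop:local}
Let $p\in[3,\infty)$ and let $u\in W^{\alpha,2}$ solve \eqref{eq:main} for $\phi\in C_0^\infty(B_2)$. Then
\[
\Big(\iint_{B_1\times B_1}\frac{|u(x)-u(y)|^p}{|x-y|^{n+s_0p}}\Big)^{1/p}\lesssim M:=\|f\|_{L^\infty(B_2)}+\|u\|_{L^\infty(B_3)}+\int_{|y|>3}\frac{|u(y)|}{|y|^{n+2\alpha}}\dd y.
\]
\end{prop}

\begin{proof}
Truncating $u$ at the heights $\pm M$ does not change it on $B_3$ and changes $f$ on $B_2$ by $O(M)$. After dividing by a multiple of $M$, we can therefore apply Lemma~\ref{lem:key} with $q:=p-1$ and $\delta:=2c_1\lambda\sqrt p$. We do so for $(u,k)$ and for $(-u,-k)$.

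Let $E:=\{u\le k\}$ and $F:=\{u\ge k\}$. These sets cover $\R^n$, so for $r>|x-y|$,
\[
\frac{|E\cap B(x,r)|+|F\cap B(y,r)|}{|B_r|}\ge\frac{|B(x,r)\cap B(y,r)|}{|B_r|}\ge1-\frac{n|x-y|}r.
\]
Hence $h_E(x)+h_F(y)\ge\log\frac1{|x-y|}-n$ for all $x\ne y$, and therefore
\[
\e^{\delta h_E(x)}+\e^{\delta h_F(y)}\gtrsim|x-y|^{-\delta/2}.
\]
Writing out $V_E$ and $V_F$ and adding the two estimates from Lemma~\ref{lem:key}, we find
\[
\iint_{B_1\times B_1}\frac{\min\{(u(x)-k)_+,(k-u(y))_+\}^q}{|x-y|^{n+2\alpha+\delta/2}}\dd x\dd y\lesssim1.
\]
The integral of the numerator over $k\in[-1,1]$ is $2^{-q}p^{-1}(u(x)-u(y))_+^p$, and $2\alpha+\delta/2=s_0p$.
\end{proof}

\subsection{Proof of the global result}

Let $L$ be the self-adjoint operator in $L^2$ associated with $\cE_{\alpha,A}$. By \cite[Thm.~1.1]{CK} and scaling, $\e^{-tL}$ has a non-negative kernel bounded by a multiple of $t(t^{1/(2\alpha)}+|x-y|)^{-n-2\alpha}$ for all $t>0$. Put $T_t:=(1+tL)^{-1}\e^{-tL}$.

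\begin{lem}\label{lem:T}
If $p\in[2,\infty)$ and $1\le r\le p$, then $\|T_1f\|_{s_0,p}\lesssim\|f\|_r$.
\end{lem}

\begin{proof}
We may assume $f\in C_0^\infty$. Let $m(x):=(1+|x|)^{-n-2\alpha}$, $G:=m*|f|$ and $w:=T_1f$. We have $w=\int_0^\infty\e^{-t}\e^{-(1+t)L}f\dd t$ and $Lw=\e^{-L}f-w$. Hence $|w|+|Lw|\lesssim G$, and $\|G\|_p\lesssim\|f\|_r$ by Young's inequality.

Let $p\ge3$. We have $m*G\lesssim G$, and $G\lesssim G(x_0)$ on $B(x_0,3)$. So Proposition~\ref{prop:local} bounds the seminorm of $w$ on $B(x_0,1)$ by a multiple of $G(x_0)$. Integrating the $p$-th power in $x_0$ controls the part $|x-y|<1$ of $[w]_{s_0,p}$. The rest is controlled by $\|w\|_p$.

Let $2\le p<3$ and $\sigma:=s_0p/2\in(\alpha,s_\kappa)$. For $g\in L^2$ we have
\[
|\cE_{\alpha,A}((1+L)^{-1}g,\phi)|\lesssim\|g\|_2\min\{\|\phi\|_2,[\phi]_{\alpha,2}\}.
\]
Splitting $\phi$ at frequency $|\xi|=1$, we may replace the minimum by $[\phi]_{2\alpha-\sigma,2}$. By Proposition~\ref{prop:apriori}, the operator $D(1+L)^{-1}$ maps $L^2$ into $L^2(|x-y|^{-n-s_0p}\dd x\dd y)$. It also maps $L^\infty$ into $L^\infty$, and hence $L^p$ into $X^{s_0,p}$ by the Riesz--Thorin theorem. Apply this to $g=\e^{-L}f$.
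\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:real}]
We first treat $p<\infty$ and $2\alpha/p\le s<s_0$. Note that $1<r<p$. For $\sigma$ close to $s$ put $\frac1{r(\sigma)}:=\frac1p+\frac{2\alpha-\sigma}n$, and let $\Delta_zw:=w(\cdot+z)-w$. The class of kernels is invariant under dilations, so Lemma~\ref{lem:T} rescales to
\[
\|\Delta_zT_tg\|_p\lesssim t^{\frac\sigma{2\alpha}-1}\min\{1,|z|t^{-\frac1{2\alpha}}\}^{s_0}\|g\|_{r(\sigma)}.
\]
As $0<\sigma<s_0$, it follows that
\begin{equation}\label{eq:weak}
\int_0^\infty\|\Delta_zT_tg\|_p\dd t\lesssim|z|^\sigma\|g\|_{r(\sigma)}.
\end{equation}

For $\psi\in C_0^\infty$, the function $T_t\psi\in W^{\alpha,2}\cap L^{r'}$ is an admissible test function, by truncation and mollification. This gives $LT_tu=T_tf$. Since $L$ is injective, the spectral theorem shows that $\int_{1/R}^RT_tf\dd t$ converges in $L^2$ to a fixed positive multiple of $u$ as $R\to\infty$.

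Choose $\sigma_0<s<\sigma_1$ close to $s$ with $\sigma_0+\sigma_1=2s$, and let $K(t,f)$ be the $K$-functional of the couple $(L^{r(\sigma_0)},L^{r(\sigma_1)})$. Applying \eqref{eq:weak} to both parts of any decomposition of $f$, we get $\|\Delta_zu\|_p\lesssim|z|^{\sigma_0}K(|z|^{\sigma_1-\sigma_0},f)$. Therefore, by real interpolation of Lebesgue spaces \cite[Thm.~5.3.1]{BL},
\[
[u]_{s,p}^p\lesssim\int_0^\infty\big(t^{-1/2}K(t,f)\big)^p\frac{\dd t}t\lesssim\|f\|_{L^{r,p}}^p\lesssim\|f\|_r^p.
\]

Let $p_0:=(n/(c_1\lambda))^2$. For $p\le p_0$ we have $\lambda^2\le(n/c_1)\lambda/\sqrt p$, so the theorem is proved. For $p_0<p\le\infty$ we have $\lambda/\sqrt p\le\lambda^2$, so it suffices to consider $s<2\alpha/p+2\alpha/p_0$. Then $\sigma:=s+n/p_0-n/p$ satisfies
\[
\frac{2\alpha}{p_0}\le\sigma<\frac{2\alpha+n}{p_0}=s_0(p_0).
\]
The pairs $(\sigma,p_0)$ and $(s,p)$ lead to the same $r$. By the Sobolev embedding, $[u]_{s,p}\lesssim[u]_{\sigma,p_0}\lesssim\|f\|_r$.
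\end{proof}

\subsection{Comparison with earlier results}

The results of \cite{KMS,ABES} concern $p$ close to $2$, and the case $p=\infty$ is the non-local De Giorgi--Nash theorem \cite{Kas,CK}. The proof of Proposition~\ref{prop:local} uses neither. For $p=p_0$ that proposition gives an interior H\"older estimate with exponent $2\alpha/p_0\simeq\lambda^2$, which removes the loss in \cite{Mos}.

Interpolating between the optimal results for $p=2$ and $p=\infty$ would only give the gain $\lambda/p+\lambda^2$. For $1\ll p\ll\lambda^{-2}$ this is of smaller order than \eqref{eq:real}. We claim no uniformity as $\alpha\to1$.

\section{Optimality of the exponents}\label{sec:opt}

In this section, an \emph{example} is a kernel satisfying \eqref{eq:ell} together with a weak solution $u\in W^{\alpha,2}$ to $\Lop_{\alpha,A}u=f$ for some $f\in L^1\cap L^\infty$. Combined with Theorems~\ref{thm:global} and~\ref{thm:real}, the next three theorems give the values of $s^*$ stated in the introduction. Since $s^*\le1$, the scalar upper bounds need only be proved for small $\lambda$.

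\subsection{Systems}

The solution is modelled on a snowflake embedding. As in Assouad's construction \cite{Ass}, distant scales share the same coordinates.

\begin{thm}\label{thm:sys}
Let $s_\kappa<s<\min\{1,2\alpha\}$. For some $N$ there is an example with $u\notin W^{s,2}$. If $\kappa=2\lambda/(1+\lambda^2)$, the kernel can be taken Hermitian.
\end{thm}

\begin{proof}
Fix a small $\eta>0$. For $b>2$, let $m$ be the measure $|\xi|^{-n}\dd\xi$ on $\{1\le|\xi|<b\}$, and let $\sum_{l=1}^Mm_l\delta_{\xi_l}$ be a discrete measure on this annulus with the same mass. For $t\in\{s,s'\}$ put
\[
w_t(x):=\Big(\sqrt{m_l}\sum_{j\ge0}|b^j\xi_l|^{-t}\e^{\im b^j\xi_l\cdot x}\Big)_{l=1}^M\in\IC^M=\R^{2M}.
\]
These functions are bounded and $t$-H\"older, and $(-\Delta)^\alpha w_s=(-\Delta)^{s'}w_{s'}$ in the sense of distributions. We use the real inner product on $\R^{2M}$ and write $z=y-x$. We claim that $b$, the discrete measure and $z_0\le1$ can be chosen such that
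\begin{equation}\label{eq:gram}
\big|Dw_t\cdot Dw_{t'}-I(\tfrac{t+t'}2)|z|^{t+t'}\big|\le\eta|z|^{t+t'}\qquad(t,t'\in\{s,s'\},\ |z|\le z_0).
\end{equation}

The $j$-th term in the $l$-th coordinate of $Dw_t$ is at most $2\sqrt{m_l}|z|^t\exp(-a|\log(b^j|\xi_l||z|)|)$, where $a:=\min\{s',1-s\}$. So the products of terms with different $j$ contribute $O(b^{-a/2}\log b)|z|^{t+t'}$, which is small for large $b$. We fix such a $b$. The products with equal $j$ contribute $|z|^{t+t'}\sum_lm_l\Phi(\xi_l,z)+O(|z|^2)$, where
\[
\Phi(\xi,z):=\sum_{j\in\mathbb Z}\frac{|\e^{\im b^j\xi\cdot z}-1|^2}{(|b^j\xi||z|)^{t+t'}},\qquad\int\Phi(\xi,z)\dd m(\xi)=I(\tfrac{t+t'}2).
\]
Since $\Phi$ is continuous and $\Phi(\xi,bz)=\Phi(\xi,z)$, the Riemann sums converge uniformly in $z$. This proves \eqref{eq:gram}.

Let $\chi(x):=\exp(-(1+|x|^2)^{1/2})$, $u:=\chi w_s$, $v:=\chi w_{s'}$ and
\[
\zeta:=Du,\qquad\sigma:=\frac1{\omega(s)}\Big(Du-\frac{I(\alpha)}{I(s')}|z|^{s-s'}Dv\Big).
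\]
We have $D(\chi w_t)=\chi(x)(Dw_t+O(|z|))$ for $|z|\le1$. After decreasing $z_0$, we deduce from \eqref{eq:gram} that for $|z|\le z_0$,
\[
\big(|\zeta|^2,\ |\sigma|^2,\ \sigma\cdot\zeta\big)=\chi(x)^2I(s)|z|^{2s}\big((1,1,\omega(s))+O(\eta)\big).
\]
In particular, $u\in W^{\alpha,2}\setminus W^{s,2}$. Recall that $\omega(s)>\kappa$, and take $\eta$ small. We define $A$ for $|z|\le z_0$ as follows.

If $\kappa=\lambda^2$, let $R$ be the rotation in the plane of $\zeta$ and $\sigma$ that takes the first direction to the second. Then $A:=a_0|\sigma||\zeta|^{-1}R$ satisfies \eqref{eq:ell} for a constant $a_0$ slightly less than $\lambda^{-1}$.

In the Hermitian case, $2\sigma\cdot\zeta\ge\kappa(|\sigma|^2+|\zeta|^2)$, that is, $|\sigma-\zeta/\kappa|\le(\kappa^{-2}-1)^{1/2}|\zeta|$. Let $R$ be a reflection exchanging the directions of $\zeta$ and $\sigma-\zeta/\kappa$. Then $A:=\kappa^{-1}+|\sigma-\zeta/\kappa||\zeta|^{-1}R$ is symmetric with spectrum in $[\lambda,\lambda^{-1}]$, and we put $a_0:=1$.

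In both cases $A\zeta=a_0\sigma$. For $|z|>z_0$ let $A$ be the identity. If $\Lambda_\beta$ denotes $\Lop_{\beta,1}$ with the kernel restricted to $|z|\le z_0$, then
\[
\Lop_{\alpha,A}u=\frac{a_0}{\omega(s)}\Big(\Lambda_\alpha u-\frac{I(\alpha)}{I(s')}\Lambda_{s'}v\Big)+2\int_{|z|>z_0}\frac{u-u(\cdot+z)}{|z|^{n+2\alpha}}\dd z.
\]
The last term is in $L^1\cap L^\infty$. For bounded $t$-H\"older functions $w$ with $t+1>2\beta$ we have
\[
\Lambda_\beta(\chi w)=\chi\Lambda_\beta w+w\Lambda_\beta\chi-2\int_{|z|\le z_0}\frac{\Delta_z\chi\,\Delta_zw}{|z|^{n+2\beta}}\dd z=I(\beta)\chi(-\Delta)^\beta w+O(\chi).
\]
We apply this with $(\beta,w)=(\alpha,w_s)$ and $(s',w_{s'})$. The leading terms cancel, so $\Lop_{\alpha,A}u\in L^1\cap L^\infty$.
\end{proof}

\subsection{Complex equations}

Here a point singularity suffices, as in the second order examples of \cite{DG,MNP}. In this subsection and the next, implicit constants depend only on $n$ and $\alpha$.

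\begin{thm}\label{thm:complex}
There is $C=C(n,\alpha)$ such that for small $\lambda$ there is an example with $N=1$ for which $u\notin W^{s,p}$ whenever $s-\frac np\ge\alpha-\frac n2+C\lambda^2$.
\end{thm}

Thus, apart from the Sobolev embedding, complex equations gain no more than $O(\lambda^2)$ derivatives in any $L^p$.

\begin{proof}
Let $d:=n/2-\alpha$, let $\eps>0$ be small, and put $\gamma:=-d+\eps+\im$. Take $A(x,y):=a(|y|/|x|)$, where $a(t)=a(1/t)$ and
\[
a:=1+\im b_1\one_{J_1}+\im b_2\one_{J_2}\ \text{ on }[1,\infty),\qquad J_1:=(\e^{\pi/2},\e^\pi),\quad J_2:=(\e^\pi,\e^{2\pi}),
\]
with real $b_1,b_2$. By homogeneity, $\Lop_{\alpha,A}|x|^\gamma=2m|x|^{\gamma-2\alpha}$ for $x\ne0$, where
\[
m=\mathrm{p.v.}\!\int\frac{a(|y|)(1-|y|^\gamma)}{|y-e_1|^{n+2\alpha}}\dd y=\int_{|y|>1}\frac{a(|y|)\Pi(|y|)}{|y-e_1|^{n+2\alpha}}\dd y,
\]
\[
\Pi(t):=(1-t^\gamma)(1-t^{-2d-\gamma})=1+t^{-2d}-2t^{-d}\cosh((\eps+\im)\log t).
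\]
We have substituted $y\mapsto y/|y|^2$ in the unit ball. Under this substitution the ball of radius $\delta$ excluded at $e_1$ is invariant up to a set that contributes $O(\delta^{2-2\alpha})$.

Write $m=m_0+\im b_1m_1+\im b_2m_2$, with $|m_j|\lesssim1$. For $\eps=0$ we have $\Pi=|1-t^\gamma|^2$, so $\Re m_1,\Re m_2\simeq1$. From $\Im\Pi=-2t^{-d}\sinh(\eps\log t)\sin(\log t)$ we get $-\Im m_1\simeq\Im m_2\simeq\eps$. The real linear system $m=0$ thus has determinant of size $\eps$ and a solution with $|b_j|\lesssim1/\eps$. For $\eps=C\lambda^2$, the kernel $\lambda A$ satisfies \eqref{eq:ell}.

Let $u:=\chi|x|^\gamma$ with $\chi\in C_0^\infty$ equal to $1$ on $B_1$. A decomposition into dyadic annuli shows that $u\in W^{\alpha,2}$ and that $u\notin W^{s,p}$ if $s-n/p\ge\Re\gamma$. For $x\neq0$ let $f(x):=\Lop_{\alpha,A}u(x)$. On $B_{1/2}$ this equals $\Lop_{\alpha,A}((\chi-1)|x|^\gamma)$ and is bounded. Elsewhere it is $O(|x|^{-n-2\alpha})$, because $A(x,y)=1$ for $|x-y|<|x|/2$. Finally, test functions vanishing near $0$ are dense in $W^{\alpha,2}\cap L^1$ since $2\alpha<n$. So $u$ is a weak solution.
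\end{proof}

\subsection{Real equations}

Now the singularity is spread over a Cantor set of codimension slightly larger than $2\alpha$. Two highly conducting networks carry values of opposite sign towards it. One may view this as a branching version of the isotropic example in \cite{PS}.

\begin{thm}\label{thm:cantor}
There is $C=C(n,\alpha)$ such that for small $\lambda$ and every $p\in[2,\infty]$ there is an example with $N=1$ and real $A$ for which $u\notin W^{s,p}$ whenever
\[
s\ge\frac{2\alpha}p+C\Big(\frac\lambda{\sqrt p}+\lambda^2\Big).
\]
\end{thm}

\begin{proof}
Let $0<\theta\le n/2-\alpha$ and $0<\gamma\le\alpha$. Define $\rho$ by $(2\rho)^n=\rho^{2\alpha+\theta}$. It stays in a compact subset of $(0,1/2)$.

\emph{The solution.} Starting from $Q_0:=[-\frac12,\frac12]^n$, we give each cube $Q$ of side $\ell_Q$ its $2^n$ children of side $\rho\ell_Q$, concentric with its dyadic subcubes. The cubes of generation $k$ have total volume $\rho^{k(2\alpha+\theta)}$. Let $\hat Q$ be the parent of $Q$, and let $Q^*$ be $Q$ without its children. The sets $Q^*$ partition $Q_0$ up to a null set.

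The children have distance at least $c_2\ell_Q$ from $\partial Q$ and from the center $x_Q$. Fix $\psi\in C_0^\infty(B_{c_2/2})$ with $|\psi|\le1$ and $\psi=\pm1$ on balls $P^\pm$. Let $P_Q^\pm:=x_Q+\ell_QP^\pm\subset Q^*$ and
\[
u:=\sum_{k\ge0}u_k,\qquad u_k:=\rho^{k\gamma}\sum_{\ell_Q=\rho^k}\psi\Big(\frac{\cdot-x_Q}{\ell_Q}\Big).
\]
Interpolating between $L^2$ and $W^{1,2}$ gives $\|u_k\|_{\alpha,2}^2\lesssim\rho^{k(2\gamma+\theta)}$, so $u\in W^{\alpha,2}$. The sets $P_Q^+\times P_Q^-$ of generation $k$ contribute at least a fixed multiple of $\rho^{k(2\alpha+\theta+(\gamma-s)p)}$ to $[u]_{s,p}^p$. Thus, with the obvious change for $p=\infty$,
\begin{equation}\label{eq:fail}
u\notin W^{s,p}\quad\text{if}\quad s>\gamma+(2\alpha+\theta)/p.
\end{equation}

\emph{The error.} Let $x\in Q^*$ with $Q$ of generation $k$. For all $j$ we have $|\Lop_{\alpha,1}u_j|\lesssim\rho^{j(\gamma-2\alpha)}$. The function $\sum_{j>k}|u_j|$ is bounded by $\rho^{k\gamma}$ and vanishes on $B(x,c_2\rho^{k+1})$. Hence
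\[
\sum_j|\Lop_{\alpha,1}u_j(x)|\lesssim\ell_Q^{\gamma-2\alpha}.
\]
Outside $Q_0$ the same sum is $O((1+|x|)^{-n-2\alpha})$. Summing over the descendants of $Q$, we find that $e:=\Lop_{\alpha,1}u$ is an integrable function with
\[
|e|\lesssim\ell_Q^{\gamma-2\alpha}\ \text{ on }Q^*,\qquad\int_Q|e|\lesssim\ell_Q^{n+\gamma-2\alpha}\sum_{j\ge0}\rho^{j(\gamma+\theta)}\lesssim\frac{\ell_Q^{n+\gamma-2\alpha}}\theta.
\]

\emph{The kernel.} We carry the positive and negative parts $e_\pm$ of $e$ up the tree. For $Q\ne Q_0$ put
\[
g_Q^\pm:=e_\pm\one_{Q^*}+\frac{\one_{P_Q^\pm}}{|P_Q^\pm|}\int_{Q\setminus Q^*}e_\pm,\qquad\text{so that}\quad0\le g_Q^\pm\lesssim\frac{\ell_Q^{\gamma-2\alpha}}\theta,\quad\int g_Q^\pm=\int_Qe_\pm.
\]
For $x\in Q^*$ and $y\in P_{\hat Q}^\pm$ we have $\pm(u(y)-u(x))\ge(\rho^{-\gamma}-1)\ell_Q^\gamma\gtrsim\gamma\ell_Q^\gamma$. For these pairs define
\[
a(x,y):=\frac{g_Q^\pm(x)\,|x-y|^{n+2\alpha}}{|P_{\hat Q}^\pm|\,|u(x)-u(y)|},
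\]
and let $a:=0$ elsewhere. Then $0\le a\le C_2/(\gamma\theta)$. Let $\phi\in C_0^\infty$ be real, with mean $\phi_Q^\pm$ on $P_Q^\pm$. We compute
\[
\cE_{\alpha,a}(u,\phi)=\sum_\pm\mp\sum_{Q\ne Q_0}\Big(\int_{Q^*}e_\pm\phi+\phi_Q^\pm\int_{Q\setminus Q^*}e_\pm-\phi_{\hat Q}^\pm\int_Qe_\pm\Big).
\]
The second term for $Q$ cancels the third terms for its children, and the remainder after $k$ generations tends to $0$ because $e\in L^1$. With $\Omega:=Q_0\setminus Q_0^*$ we obtain
\[
\cE_{\alpha,1+a}(u,\phi)=\int_{\R^n\setminus\Omega}e\,\phi+\phi_{Q_0}^+\int_\Omega e_+-\phi_{Q_0}^-\int_\Omega e_-.
\]
The right-hand side is $\int f\phi$ with $f\in L^1\cap L^\infty$.

Finally, choose $\theta:=\min\{\lambda\sqrt p,\,n/2-\alpha\}$ and $\gamma:=2C_2\lambda^2/\theta$. For small $\lambda$ we have $\gamma\le\alpha$, and $A:=\lambda(1+a)$ satisfies \eqref{eq:ell}. Since $\gamma+\theta/p\lesssim\lambda/\sqrt p+\lambda^2$, the claim follows from \eqref{eq:fail}.
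\end{proof}

\subsection{Real equations are strictly more regular than systems}

Theorem~\ref{thm:sys} suggests that $s_\kappa$ could also be the threshold for a real equation. This is never the case.

\begin{prop}
Let $N=1$ and $\kappa=2\lambda/(1+\lambda^2)$. For real kernels, Proposition~\ref{prop:apriori} and Theorem~\ref{thm:global} hold with $s_\kappa$ in {\rm(a)} replaced by a larger number that depends only on $n,\alpha,\lambda$.
\end{prop}

\begin{proof}
Let $\eps:=2(s_\kappa-\alpha)\in(0,1)$. We first find $z_1,\dots,z_4\in\R^n$ for which
\begin{equation}\label{eq:four}
|v_i-v_j|=|z_i-z_j|^{-\eps}|w_i-w_j|\qquad(1\le i<j\le4)
\end{equation}
has only constant real solutions. For some choice of signs, \eqref{eq:four} reads $v_i-v_j=a_{ij}(w_i-w_j)$ with $a_{ij}=\pm|z_i-z_j|^{-\eps}$. Normalizing $v_4=w_4=0$ and eliminating $v$ leaves a linear system with determinant
\[
(a_{14}-a_{12})(a_{24}-a_{23})(a_{34}-a_{13})-(a_{24}-a_{12})(a_{34}-a_{23})(a_{14}-a_{13}).
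\]
This is real analytic on the connected set of distinct points. Suppose it vanishes identically. Since $|t|^{-\eps}$ is not meromorphic at $t=0$, letting $z_1\to z_2$ shows that the coefficient of $a_{12}$ vanishes identically. Letting $z_3\to z_4$, so does the coefficient of $a_{12}a_{34}$. But the latter is $a_{14}-a_{13}+a_{23}-a_{24}$, which is unbounded as $z_1\to z_4$. Hence almost every configuration works for all signs, and we fix one.

Put $U_{ij}:=|w_i-w_j||z_i-z_j|^{-s}$ and $V_{ij}:=|v_i-v_j||z_i-z_j|^{-s'}$. By homogeneity and compactness there is $b>0$ such that
\[
\sum U_{ij}V_{ij}\le\frac{1-b}2\sum(U_{ij}^2+V_{ij}^2)
\]
for all $s$ near $s_\kappa$. Given real functions $w,v$, we apply this to $w_i=r^{-s}w(x+rOz_i)$ and $v_i=r^{-s'}v(x+rOz_i)$. We integrate with respect to $\mathrm{d}x\dd r/r$ and Haar measure on the rotations $O$. The result is
\[
\int|Dw||Dv|\dd\nu\le1-b\qquad\text{if}\quad[w]_{s,2}=[v]_{s',2}=1.
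\]

Let $H_R$ consist of the real $L^2$-functions with Fourier support in $\{R^{-1}\le|\xi|\le R\}$. Let $w\in H_R$ with $[w]_{s,2}=1$, and let $v$ be the positive multiple of $(-\Delta)^{s-\alpha}w$ with $[v]_{s',2}=1$. By Plancherel's theorem, $\cE_{\alpha,1}(w,v)=(1-\omega(s)^2)^{1/2}$. Since $|\kappa A-1|\le(1-\kappa^2)^{1/2}$,
\[
\kappa\,\cE_{\alpha,A}(w,v)\ge(1-\omega(s)^2)^{1/2}-(1-b)(1-\kappa^2)^{1/2},
\]
which is positive for $s$ near $s_\kappa$. For real $u$ as in Proposition~\ref{prop:apriori}, let $u_R\in H_R$ solve $\cE_{\alpha,A}(u_R,\cdot)=\cE_{\alpha,A}(u,\cdot)$ on $H_R$. The last estimate gives $[u_R]_{s,2}\lesssim M$. These Galerkin approximations converge to $u$ in $\dot W^{\alpha,2}$, and Fatou's lemma yields $[u]_{s,2}\lesssim M$.
\end{proof}

\end{document}
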